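\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fg}{\mathfrak g}
\newcommand{\bG}{\mathbf G}
\newcommand{\Db}{D^b_c}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
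\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\spc}{sp}
\DeclareMathOperator{\dlog}{dlog}

\title{Sato--Tate groups of exponential sums on $\Gm^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a nondegenerate Laurent polynomial in $d\ge2$ variables whose Newton polytope contains the origin in its interior and has normalized volume $N$. We study, in large characteristic, the group that governs the sums $\sum_x\chi(x)\psi(f(x))$ as the multiplicative character $\chi$ varies. If $f$ is primitive and indecomposable and $N>4^{d+1}$, this group is $\SL_N$, $\Sp_N$ or $\SO_N$ up to scalars. The threshold is sharp up to a factor $O(\sqrt d)$.

The proof uses a comparison, valid for every pure family of exponential sums over $\Z$, between the tannakian group in large characteristic and the Galois group of a system of difference equations. This comparison also gives an equidistribution theorem in varying characteristic with no hypothesis on the tannakian groups.
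\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $k$ be a finite field with $q$ elements and characteristic $p$, let $\psi$ be a nontrivial additive character of $k$, and put $T=\Gm^d$. A Laurent polynomial $f$ over $k$ defines the sums
\[
S(f,\chi)=(-1)^dq^{-d/2}\sum_{x\in T(k)}\chi(x)\psi(f(x)),
\]
indexed by the characters $\chi$ of $T(k)$. They are the Mellin transform of the perverse sheaf $M_f=\cL_\psi(f)[d](d/2)$. The distribution of such a transform is controlled by a tannakian group.

\begin{enumerate}[(a)]
\item Gabber and Loeser \cite{GL} constructed these groups. For $d=1$, Katz \cite{Ka12} proved the equidistribution theorem and computed the groups in many examples.

\item Forey, Fres\'an and Kowalski \cite{FFK} proved equidistribution over the extensions of a fixed field in every dimension; see also \cite{Zu}. The sums $S(f,\chi)$ are the first example in their introduction. Their general theorem produces a compact group but does not identify it.

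\item Bah and Shuddhodan \cite[Cor.~1.4]{BS} allowed the characteristic to vary. They assume that the geometric and arithmetic groups of all members of the sequence are conjugate to one fixed group.

\item On abelian varieties in characteristic zero, Kr\"amer \cite{Kr} related the weights of the tannakian group to the Gauss map. Big monodromy theorems in that setting are due to Lawrence and Sawin \cite{LS} and to Javanpeykar, Kr\"amer, Lehn and Maculan \cite{JKLM}.
\end{enumerate}

To obtain a Sato--Tate law for a given sum as $p\to\infty$, one must therefore know that the groups stabilize, and one must compute the limit. We solve the first problem for all pure families over $\Z$. We solve the second for nondegenerate $f$ with $0$ inside the Newton polytope, apart from finitely many polytopes in each dimension, for which we give a short list of possible groups.

\subsection{Statements}

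Fix a prime $\ell$ and an isomorphism $\Ql\simeq\C$. Weights are taken with respect to it. For a perverse sheaf on $T/k$ that is pure of weight zero, $\Theta(\chi)$ denotes the unitary Frobenius class at an unramified character $\chi$. Averages are taken over these characters. At bounded complexity they omit a proportion $O(1/q)$ of all characters \cite[Th.~1.3]{BS}.

\subsubsection{Laurent polynomials}
Write $f=\sum_{m\in\mathcal A}c_mx^m$ with $c_m\ne0$. Assume that the convex hull $\Delta$ of $\mathcal A\subset\Z^d$ contains $0$ in its interior. Put $N=d!\operatorname{vol}\Delta$ and $\theta f=\sum c_mx^m\,m$, the vector of derivatives $x_i\partial_if$. For a face $R$ of $\Delta$, let $f_R$ be the sum of the terms with $m\in R$. We call $f$
\begin{itemize}
\item \emph{nondegenerate} if $\theta f_R$ has no zero on $T(\bar k)$ for every proper face $R$, as in \cite{Ko,AS,DL};
\item \emph{primitive} if $\mathcal A$ generates $\Z^d$;
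\item \emph{indecomposable} if $\mathcal A$ does not lie in the union of two complementary proper subspaces of $\Q^d$;
\item \emph{odd} if $f(x)+f(c/x)$ is constant for some $c\in T(\bar k)$.
\end{itemize}
An imprimitive polynomial is pulled back along an isogeny. For a primitive decomposable one, $S(f,\chi)$ is a product of sums in fewer variables. Let $G_f$ be the geometric tannakian group of $M_f$, and $G_f'$ the derived group of its identity component.

\begin{thm}[big monodromy]\label{thm:main}
Let $d\ge2$, and let $\Delta$ be a lattice polytope with $0$ in its interior. There is $p_0=p_0(\Delta,\ell)$ with the following property. Let $p>p_0$, and let $f$ be nondegenerate, primitive and indecomposable over $k$, with Newton polytope $\Delta$. Then $G_f\subseteq\Gm\cdot G_f'\subseteq\GL_N$, and one of the following holds.
\begin{enumerate}
\item $G'_f=\SL_N$ and $f$ is not odd; or $G'_f=\Sp_N$ and $f$ and $d$ are odd; or $G'_f=\SO_N$, $f$ is odd and $d$ is even.
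\item $G'_f$ is the image of $\SL_{2d}$ in $\Lambda^d\C^{2d}$, of a spin group in a spin or half-spin representation of dimension $N\le2\cdot4^d$, or of $E_6$ or $E_7$ in dimension $27$ or $56$.
\end{enumerate}
In particular, \textup{(1)} holds whenever $N>4^{d+1}$.
\end{thm}

No genericity is required of $f$ beyond the stated conditions. For each $d$, only finitely many $\Delta$ up to $\GL_d(\Z)$ satisfy $N\le4^{d+1}$ \cite{LZ}. The group $\Lambda^d\SL_{2d}$ does occur, with $N=\binom{2d}d$ (Remark~\ref{rem:sharp}). We do not decide which of the other groups in (2) occur, and our $p_0$ is not explicit.

\begin{cor}\label{cor:laws}
Assume $N>4^{d+1}$. Let $(k_j,\psi_j,f_j)$ be a sequence as in Theorem~\ref{thm:main}, with $\#k_j\to\infty$.
\begin{enumerate}
\item If no $f_j$ is odd, the classes $\Theta(\chi)$ modulo scalars become equidistributed in $\mathrm{PU}(N)^\sharp$. Thus $|S(f_j,\chi)|$ is distributed as $|\Tr g|$ for a Haar random $g\in\mathrm U(N)$.
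\item Suppose $f_j(1/x)=-f_j(x)$. For odd $d$, the classes become equidistributed in $\mathrm{USp}(N)^\sharp$. For even $d$, the sign $\det\Theta(\chi)$ depends only on $j$. Along indices with a fixed sign, the limit law is Haar measure on the corresponding component of $\mathrm O(N)$.
\item Suppose that the $f_j$ are reductions of one $f\in\Z[x^{\pm1}]$, that $f$ is nondegenerate and not odd over $\overline\Q$, and that $p_j\to\infty$. If the product of the $N$ critical points of $f$ is not in $\{\pm1\}^d$, the classes become equidistributed in $\mathrm U(N)^\sharp$.
\end{enumerate}
\end{cor}

For example, (1) applies to $x^n+y^n+(xy)^{-n}+x+y$ for every $n\ge5$, with $N=3n^2$.

\subsubsection{Arbitrary families}
Let $B$ be an integral scheme of finite type over $\Z[1/\ell]$ whose function field has characteristic zero. Let $\Omega\subset\C$ be an algebraic closure of that field. Put $Y=T\times\A^1$, with coordinates $(x,t)$ and projection $\pi\colon Y\to T$. Here $d\ge1$ is arbitrary.

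Let $K\in\Db(Y\times B,\Ql)$. Assume that, for all finite fields $k$ and all $b\in B(k)$, the fibre $K_b$ is perverse and pure of a fixed weight $e$. Put
\[
M_b=R\pi_!\bigl(K_b\otimes\cL_\psi(t)\bigr)(e/2).
\]
For instance, let $K$ be the shifted constant sheaf on a closed subscheme $X\subset Y\times B$ that is smooth over $B$. The Mellin transform of $M_b$ is then the normalized sum of $\chi(x)\psi(t)$ over $X_b(k)$.

Let $\mathcal K$ be the space of global sections of the regular holonomic module on $Y_\C$ attached to $K_\Omega$. Put $\lambda_i=-x_i\partial_{x_i}$, $a=-\partial_t$ and $\K=\overline{\C(a)}$. Following Loeser and Sabbah \cite{LoS}, we form the finite-dimensional space
\[
V=\K(\lambda)\otimes_{\C[\lambda,a]}\mathcal K .
\]
Multiplication by $x_i$ is semilinear for the shift $\lambda_i\mapsto\lambda_i+1$, so $V$ is a difference module. In the example, it expresses the contiguity relations of the integrals of $x^\lambda e^{at}$ over $X$. Let $G$ be its Galois group, that is, the tannakian group of the category of difference modules it generates. We will see that $G$ is reductive and defined over $\C$. Let $Z$ be the connected centre of $G^\circ$.

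\begin{thm}[comparison]\label{thm:comparison}
For every $m$ there is a dense open subset $B_m\subseteq B$ with the following property. For all $b\in B_m(k)$ and all $\psi$, the complex $M_b$ is perverse and pure of weight zero, of tannakian dimension $\dim V$. In a suitable basis, its geometric tannakian group $G_b$ satisfies
\[
G_b\subseteq G,\qquad G_b\cdot Z=G,
\]
and has the same invariants as $G$ in the tensor powers of degree at most $m$ of the sum of the standard representation and its dual.
\end{thm}

Thus $G_b^\circ$ and $G^\circ$ have the same derived group, and $G_b=G$ if $G^\circ$ is semisimple. Equality cannot hold in general. The skyscraper sheaf at $2\in\Gm$ has $G=\Gm$, while every $G_b$ is finite.

\begin{cor}[horizontal equidistribution]\label{cor:horizontal}
Let $b_j\in B(k_j)$ be a sequence with only finitely many terms in each proper closed subset of $B$, and choose any characters $\psi_j$. Let $K_G$ be a maximal compact subgroup of $G$. There are matrices $\gamma_j$ normalizing $K_G$, each generating a relatively compact group, such that
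\begin{equation}\label{eq:coset}
\underset{\chi}{\operatorname{avg}}\ \varphi\bigl(\Theta_{M_{b_j}}(\chi)\bigr)-\int_{K_G}\varphi(\gamma_jg)\,dg\longrightarrow0
\end{equation}
for every continuous class function $\varphi$ on the unitary group of rank $\dim V$.
\end{cor}

For $B=\operatorname{Spec}\Z[1/n\ell]$, the hypothesis says that $p_j\to\infty$. The moving coset is unavoidable, as one sees by multiplying all the sums by $\psi(1)$.

Theorem~\ref{thm:comparison} is modelled on Katz's comparison of differential Galois groups with monodromy groups of Fourier transforms \cite[Ch.~14]{Ka90}. The variation of tannakian groups on abelian schemes is studied in \cite{KW,CL}.

\subsection{Outline of the proofs}

Both $G$ and $G_b$ are compared with a larger group $\bG$, attached to $K_\Omega$ on $T\times\A^1$. Specialization followed by the twist by $\cL_\psi$ is a tensor functor along an ultrafilter of points $b$, and this embeds $G_b$ in $\bG$. A simple object has invariants under $G$, or under $G_b$, exactly when it is supported on $\{1\}\times\A^1$. Theorem~\ref{thm:comparison} follows.

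To compute $G$ for a Laurent polynomial we let $a\to\infty$ with $y=\lambda/a$ fixed. The difference module splits into lines indexed by the solutions of $\theta f=-y$. This limit appears in \cite{MT}, and its use here follows the idea of Kr\"amer's theorem \cite{Kr}.

The new step is to let $y$ tend to infinity as well. This gives a linear map that sends \emph{every} weight of $V$ to a \emph{vertex} of the polar polytope $\Delta^\circ$. A second valuation shows that the edges of $\Delta^\circ$ come in complete families of root strings. Convexity then leaves only the groups of Theorem~\ref{thm:main}.

\S\ref{sec:prelim} collects the tools, \S\ref{sec:mellin} treats the difference modules, and \S\ref{sec:comparison} proves the comparison. \S\ref{sec:weights} computes $G$, and \S\ref{sec:final} returns to finite fields.

\section{Preliminaries}\label{sec:prelim}

On $T$ and on $Y$, convolution means $A*A'=R\mathrm m_*(A\boxtimes A')$, where $\mathrm m$ is the group law. We put $A^\vee=\mathrm{inv}^*DA$.

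\subsection{Tannakian groups and Weyl sums}

We use the following facts.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} Over $\bar k$, the quotient of the category of perverse sheaves on $T$ by those of Euler characteristic zero is neutral tannakian, with unit $\delta_1$. It is the heart of the corresponding Verdier quotient, where both convolutions agree \cite[\S\S3.6--3.7]{GL}. A pure perverse sheaf is geometrically semisimple, so its group is reductive. Its classes $\Theta(\chi)$ are those of the sum of its non-negligible arithmetic constituents. The multiplicity space of $\delta_1$ in a semisimple $P$ is $\cH^0(P)_1$ \cite[Lem.~5.2]{BS}.

\item\label{T2} The complexity of a complex bounds the dimensions of its stalks. Bounded complexity is preserved by the six operations and by nearby cycles for fixed morphisms, uniformly in $p$ \cite{SFFK}, \cite[\S2.3]{BS}.

\item\label{T3} Let $M$ be perverse and pure of weight zero, of complexity at most $C$, with geometric group $G_M\subseteq\GL_N$. For a representation $\rho$ of $\GL_N$,
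\[
\underset{\chi}{\operatorname{avg}}\ \Tr\rho(\Theta(\chi))=\Tr\bigl(\mathrm{Fr}\mid\rho^{G_M}\bigr)+O_{C,\rho}(q^{-1/2}).
\]
Indeed, the summands of $\rho(M)$ that are geometrically sums of copies of $\delta_1$ give the main term for every $\chi$. The proof of \cite[Cor.~1.4]{BS} bounds the others. It uses the hypothesis on the groups only to exclude a summand $\delta_1$.
\end{enumerate}

\begin{lem}\label{lem:coset}
Let $M_j$ be perverse and pure of weight zero on $T/k_j$, of bounded complexity, with $\#k_j\to\infty$. Let $G\subseteq\GL_N$ be reductive. Suppose that, for each $m$ and all large $j$, the group of $M_j$ has the same tensor invariants as $G$ in degree at most $m$. Then \eqref{eq:coset} holds, with $\gamma_j$ conjugate under $G$ to a semisimplified Frobenius element for large $j$.
\end{lem}

\begin{proof}
A semisimplified Frobenius element $\gamma_j$ has unitary eigenvalues and normalizes the group of $M_j$. It therefore preserves the spaces of invariants. Since $G$ is the stabilizer of finitely many tensors, $\gamma_j$ normalizes $G$ for large $j$. By conjugacy of maximal compact subgroups, we may conjugate $\gamma_j$ under $G$ so that it normalizes $K_G$. Then $\int\Tr\rho(\gamma_jg)\,dg=\Tr(\gamma_j\mid\rho^G)$. Apply \ref{T3} and the Peter--Weyl theorem.
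\end{proof}

\begin{lem}\label{lem:reductive}
Let $G$ be reductive, and let $Z$ be the connected centre of $G^\circ$. There is a representation $W$ of $G$ such that every reductive subgroup $G_1$ with $W^{G_1}=W^G$ satisfies $G_1Z=G$.
\end{lem}

\begin{proof}
There are finitely many connected normal subgroups $Q$ with $Z\subseteq Q\subsetneq G^\circ$. By Jordan's theorem, the irreducible representations of the finite subgroups of $G/Q$ have bounded dimension. Choose an irreducible representation $\rho_Q$ of $G/Q$ of larger dimension. Let $W$ be the sum of $\C[G/G^\circ]$, $\End(\operatorname{Lie}G)$ and the $\End(\rho_Q)$.

The first summand shows that $G_1$ meets every component of $G$. The second shows that every $G_1$-submodule of $\operatorname{Lie}G$ is $G$-stable, so $Q=(G_1Z)^\circ$ is normal in $G$. If $Q\ne G^\circ$, then $G_1$ has finite image in $G/Q$ and acts irreducibly on $\rho_Q$. This is a contradiction.
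\end{proof}

\subsection{Specialization}

For $b\in B(k)$, choose a valuation ring of $\Omega$ centred at $b$ with residue field $\bar k$. For $X$ separated and of finite type over $\Z$, nearby cycles give a functor
\[
\spc_b\colon\Db(X_\Omega)\longrightarrow\Db(X_{\bar k}).
\]
It is perverse $t$-exact and commutes with duality and external products \cite[Ths.~1.7, 1.9]{HS}. There are natural base change maps, such as $\spc_bRg_*\to Rg_*\spc_b$. We say that a property holds \emph{for general $b$} if it holds on a dense open subset of $B$, for all choices of valuation ring.

\begin{lem}\label{lem:spread}
Fix complexes $A,A'$ over $\Omega$ and a morphism $g$ over $\Z$. For general $b$ the following hold.
\begin{enumerate}
\item The functor $\spc_b$ commutes with $g^*$, $Rg_*$ and $Rg_!$ on $A$. It preserves the dimension of the support and the generic ranks of the cohomology sheaves of $A$. The map $\Hom(A,A')\to\Hom(\spc_bA,\spc_bA')$ is bijective. In particular, $\spc_bA$ has complexity bounded independently of $b$.
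\item If $A$ is the generic fibre of a complex on $X\times B$, then $\spc_bA$ is its geometric fibre at $b$.
\item If $A$ is a simple perverse sheaf, so is $\spc_bA$.
\end{enumerate}
\end{lem}

\begin{proof}
This is the spreading-out principle of \cite[\S6.1]{BBD}; we recall the argument. Choose a model of $A$ over the integers of a finite extension of $\Q_\ell$. Its reduction modulo a uniformizer extends over a finite \'etale cover of a dense open subset of $B$. After shrinking, the extension is universally locally acyclic, and its images under the given operations commute with base change \cite[Finitude, 1.9, 2.13]{SGA}. Isomorphisms of integral complexes are detected on the reduction. This gives (1) and (2). Complexity is defined by generic ranks of direct images, so it is covered by (1).

For (3), part (1) shows that $\spc_b$ commutes with the intermediate extension of the local system defining $A$. The monodromy group of that local system is a compact $\ell$-adic Lie group, so its Frattini subgroup is open. The associated finite covering stays geometrically connected for general $b$, and the monodromy group is then unchanged. This is Pink's argument \cite[8.18.2]{Ka90}.
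\end{proof}

\subsection{The additive twist}

For $A\in\Db(Y_{\bar k})$, put $\cE(A)=R\pi_*(A\otimes\cL_\psi(t))$. The K\"unneth formula makes $\cE$ a symmetric monoidal functor for convolution. Over $\bar k$ or $\Omega$, put
\[
\epsilon(A)=\chi(Y,A)-\chi(T\times\{t\},A),
\]
where $t$ is a geometric generic point of $\A^1$.

\begin{lem}\label{lem:twist}
Let $A$ have coefficients in a finite extension $E$ of $\Q_\ell$ and complexity at most $C$. If $p$ is large in terms of $C$, $d$ and $E$, the following hold.
\begin{enumerate}
\item $\cE(A)=R\pi_!(A\otimes\cL_\psi(t))$. Hence $\cE(A)$ is perverse if $A$ is, and pure if $A$ is.
\item $\chi(T,\cE(A))=\epsilon(A)$.
\item If $A$ is a simple perverse sheaf not supported on $\{1\}\times\A^1$, then $\cH^0(\cE(A))_1=0$.
\end{enumerate}
\end{lem}

\begin{proof}
A pro-$p$ group acts trivially on $E^r$ once $p$ does not divide $\ell$ or the order of $\GL_r$ of the residue field. By \ref{T2}, wild inertia at $t=\infty$ therefore acts trivially on the stalks of the nearby cycles of $A$ along $t=\infty$. For the same reason, the cohomology sheaves of $Rt_!A$ and of $A|_{\{1\}\times\A^1}$ are tame at infinity.

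The stalks of the cone of the forget-supports map in (1) are the inertia cohomology groups of these nearby cycles twisted by $\cL_\psi$ \cite[Finitude, 3.11]{SGA}. They vanish because there are no wild invariants. Perversity then follows from Artin vanishing, and purity from the weight estimates for $R\pi_!$ and $R\pi_*$.

Part (2) is the Grothendieck--Ogg--Shafarevich formula for $Rt_!A\otimes\cL_\psi$.

In (3), the restriction $Q$ of $A$ to $\{1\}\times\A^1$ lies in perverse degrees $\le-1$. By (1), the stalk in question is $H^0_c(\A^1,Q\otimes\cL_\psi)$. The only possible contribution is $H^2_c(\A^1,\cH^{-2}(Q)\otimes\cL_\psi)$, which vanishes by tameness.
\end{proof}

\section{The Mellin--Laplace transform}\label{sec:mellin}

The algebra of differential operators on $Y_\C$ is generated by $x_i^{\pm1}$, $t$, $\lambda_i$ and $a$. The nontrivial relations are $x_i\lambda_i=(\lambda_i+1)x_i$ and $[t,a]=1$. For $A\in\Db(Y_\Omega)$, let $\mathcal A_{\rm dR}$ be the global sections of the associated regular holonomic complex, and put
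\[
\fM(A)=\C(\lambda,a)\otimes_{\C[\lambda,a]}\mathcal A_{\rm dR}.
\]
Its cohomology groups are \emph{systems}. By this we mean $\C(\lambda,a)$-vector spaces with commuting shift operators $x_i$ and a compatible connection $t=\partial/\partial a$. The next lemma is the version for $T\times\A^1$ of \cite[\S1.2]{LoS}.

\begin{lem}\label{lem:mellin}
The functor $\fM$ is $t$-exact and symmetric monoidal, and $\fM(A^\vee)\simeq\fM(A)^\vee$. For perverse $A$, one has $\dim\fM(A)=\epsilon(A)$. The perverse sheaves modulo those killed by $\fM$ form a full tannakian subcategory of the category of finite-dimensional systems, closed under subquotients.
\end{lem}

\begin{proof}
The functor is an Ore localization, hence exact. Direct image along the group law is the derived tensor product over $\C[\lambda,a]$, with the $x_i$ acting diagonally and $t$ by the Leibniz rule. This gives monoidality.

The space $\fM(A)$ is the de Rham cohomology of $\mathcal A_{\rm dR}\otimes x^\lambda e^{at}$. Since $\mathcal A_{\rm dR}$ is defined over a countable field, we may compute its dimension at very general complex values of $(\lambda,a)$. Twisting by $x^\lambda$ changes no Euler characteristic. Twisting a regular complex on $\A^1$ by $e^{at}$ lowers its Euler characteristic by its generic rank. Applying this to the direct image on $\A^1$ gives $\dim\fM(A)=\epsilon(A)$.

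Holonomic duality is given by $\operatorname{Ext}^{d+1}$ with values in the algebra of differential operators, and this commutes with Ore localization. On a finite-dimensional system, the Koszul resolution identifies it with the linear dual. Here left and right modules are exchanged by the anti-automorphism that fixes $\lambda$ and $a$ and sends $(x,t)$ to $(x^{-1},-t)$. This accounts for the inversion in $A^\vee$.

Finally, the perverse sheaves on $Y_\Omega$ form a full subcategory of the regular holonomic modules, closed under subquotients \cite[6.1.2]{BBD}. A subsystem of $\fM(A)$ is the localization of its preimage in $\mathcal A_{\rm dR}$. Applying this to graphs of morphisms gives full faithfulness.
\end{proof}

Let $K_\Omega$ be a semisimple perverse sheaf. Let $\bG$ be the tannakian group of the system $\fM(K_\Omega)$, a reductive group over $\C$. Every irreducible representation $\rho$ of $\bG$ is attached to a simple perverse sheaf $A_\rho$. Call $\rho$ \emph{constant} if $A_\rho$ is supported on $\{1\}\times\A^1$. Forgetting the connection gives an embedding $G\subseteq\bG_\K$.

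\begin{lem}\label{lem:G}
\begin{enumerate}
\item The group $G$ is reductive. It acts trivially on the constant $\rho$ and has no invariants in the other irreducible $\rho$.
\item The group $G$ is the base change to $\K$ of the common kernel of the constant representations of $\bG$.
\item The group $G/G^\circ$ is abelian. Each of its characters corresponds to a rank one module with a generator on which $x^m$ acts by $\zeta^m$, for a torsion point $\zeta\in T(\C)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We first show that the socle of the difference module $V$ is stable under $\partial/\partial a$. If $V'$ is simple, then $V'((\varepsilon))$ is simple over $\K(\lambda)((\varepsilon))$, as one sees by reducing a lattice modulo $\varepsilon$. Moreover $\Hom(V'((\varepsilon)),V((\varepsilon)))=\Hom(V',V)((\varepsilon))$. So the socle commutes with this extension of scalars. The semilinear automorphism $\exp(\varepsilon\,\partial/\partial a)$ commutes with the shifts, and hence preserves the socle.

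The socle also descends to $\C(a)$, so it comes from a subsystem of $\fM(K_\Omega)$. A complementary subsystem has zero socle and therefore vanishes. Thus $V$ is semisimple and $G$ is reductive.

If $\rho$ is constant, then $\fM(A_\rho)$ is spanned by shift-invariant vectors. Conversely, suppose that the $\C(a)$-space $I$ of shift-invariant vectors in $\fM(A_\rho)$ is nonzero. It is stable under $t$, so it spans $\fM(A_\rho)$. The simple module of $A_\rho$ embeds in $\fM(A_\rho)$. Clearing denominators shows that it meets the submodule $\C[\lambda]\otimes I$, and so it is contained in it. The operators $x_i-1$ are locally nilpotent there. Hence $\rho$ is constant.

(2) Sums of constant representations are closed under tensor products and duals. They are therefore the representations of a quotient of $\bG$, by a normal and hence reductive subgroup. By (1), that subgroup has the same invariants as $G$ in every representation of $\bG$. Two reductive subgroups with this property are equal.

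(3) The algebra of functions on $G/G^\circ$ corresponds to a finite \'etale $\K(\lambda)$-algebra with an action of $\Z^d$. Each of its field factors is stable under a sublattice of finite index. The branch divisor of the factor in $\A^d_\K$ is invariant under that Zariski dense lattice, so it is empty. By purity and the simple connectedness of $\A^d_\K$, the factor is $\K(\lambda)$. The algebra is thus split, with its factors permuted by a finite quotient of $\Z^d$.
\end{proof}

Part (3) is classical for $d=1$ \cite{PS}; see \cite{Po} for semiabelian varieties.

\section{Proofs of Theorem~\ref{thm:comparison} and Corollary~\ref{cor:horizontal}}\label{sec:comparison}

\begin{proof}[Proof of Theorem~\ref{thm:comparison}]
For general $b$, the complex $\spc_bK_\Omega$ is perverse and semisimple. By Lemma~\ref{lem:spread}(1), applied to perverse cohomology sheaves and to extension classes, so is $K_\Omega$. Thus \S\ref{sec:mellin} applies.

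Put $\Phi_b=\cE\circ\spc_b$. For a fixed $A$, the complex $\spc_bA$ has a fixed coefficient field and bounded complexity. So Lemma~\ref{lem:twist} applies to it for general $b$. In particular, $M_b$ is perverse and pure of weight zero, and geometrically $M_b=\Phi_b(K_\Omega)$.

\emph{The embedding.} Consider the set of all choices of $b$, of $\psi$ and of a valuation ring. Let $\cU$ be an ultrafilter on it that contains, for each dense open subset of $B$, the choices with $b$ in that subset. It suffices to prove the conclusion for $\cU$-almost all choices, for every such $\cU$. Indeed, if it failed somewhere in every dense open subset, the failing choices would form a member of some $\cU$.

Choose fibre functors $\omega_b$ on the categories of \ref{T1}, and extend them to complexes, with values in graded vector spaces. Let $\C^*$ be the ultrapower of $\C$, an algebraically closed field. Define
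\[
\omega^*(A)=\prod_{\cU}\omega_b(\Phi_bA)\qquad(A\in\Db(Y_\Omega)).
\]
For fixed $A$ and $A'$, the natural map $\Phi_b(A*A')\to\Phi_bA*\Phi_bA'$ is an isomorphism for general $b$. Hence $\omega^*$ is symmetric monoidal.

If $A$ is perverse, then for general $b$ the complex $\Phi_bA$ is perverse, of Euler characteristic $\epsilon(A)=\dim\fM(A)$. So $\omega^*$ is exact on perverse sheaves and kills those killed by $\fM$. By Lemma~\ref{lem:mellin}, it induces a fibre functor on $\Rep\bG$ with values in $\C^*$-vector spaces.

This fibre functor is isomorphic to the tautological one \cite[Th.~3.2]{DM}. The isomorphism is represented by bases of the spaces $\omega_b(M_b)$. In these bases, any given $\bG$-invariant tensor is $G_b$-invariant for almost all $b$. Since $\bG$ is the stabilizer of finitely many tensors, $G_b\subseteq\bG$ for almost all $b$.

Every irreducible $\rho$ is the image of a $\bG$-invariant idempotent of a tensor space. So, for almost all $b$, the object $\Phi_b(A_\rho)$ corresponds to $\rho|_{G_b}$.

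\emph{The invariants.} If $\rho$ is constant, then $\Phi_b(A_\rho)$ is supported at $1$, and $G_b$ acts trivially on $\rho$.

Suppose that $\rho$ is not constant. For general $b$, the sheaf $\spc_bA_\rho$ is simple and is not supported on $\{1\}\times\A^1$. It is a geometric constituent of a convolution of copies of $K_b$ and $K_b^\vee$, which is a mixed complex. It therefore has a pure model over a finite field \cite[\S5.3]{BBD}. By Lemma~\ref{lem:twist}, the sheaf $\Phi_b(A_\rho)$ is semisimple and has no summand $\delta_1$. Thus $\rho^{G_b}=0$.

By Lemma~\ref{lem:G}(2), $G$ is the kernel of a finite sum of constant representations. Hence $G_b\subseteq G$ for almost all $b$. The two groups have the same invariants in any given representation of $\bG$, in particular in any given tensor space. Taking the degree large enough to include the representation $W$ of Lemma~\ref{lem:reductive} gives $G_bZ=G$.
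\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:horizontal}]
The sequence eventually lies in each $B_m$. The characteristics tend to infinity, and the $M_{b_j}$ have bounded complexity by Lemma~\ref{lem:spread} and \ref{T2}. Apply Lemma~\ref{lem:coset}.
\end{proof}

\section{Critical points and weights}\label{sec:weights}

In this section $d\ge2$, and $f$ is a nondegenerate, primitive and indecomposable Laurent polynomial over $\Omega\subset\C$. We take for $K_\Omega$ the constant sheaf on the graph of $f$, shifted by $d$. We write $G'$ for the derived group of $G^\circ$.

For a facet $F$ of $\Delta$, let $n_F$ be the linear form equal to $1$ on $F$. Let $v_F$ be the normalized volume of the convex hull of $0$ and $F$. The $n_F$ are the vertices of the polar polytope $\Delta^\circ$, and $\sum v_F=N$. We use two consequences of nondegeneracy \cite{Ko,Be}.
\begin{enumerate}[label=(K\arabic*)]
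\item\label{K1} The graded ring of $\C[T]$ for the Newton filtration is free of rank $N$ over the polynomial ring on the classes of the $x_i\partial_if$. In particular, $\theta f\colon T\to\A^d$ is finite of degree $N$.
\item\label{K2} For a facet $F$, the map $\theta f_F\colon T\to\A^d$ is generically finite of degree $v_F$. For every proper face $R$, the map $\theta f_R$ dominates the linear span of $R$.
\end{enumerate}

\subsection{The formal splitting}

Put $\hbar=1/a$ and $y=\hbar\lambda$. Let $L$ be an algebraic closure of $\C(y)$, and let $\Gamma$ be its Galois group. Let $\xi_1,\dots,\xi_N\in T(L)$ be the solutions of $\theta f(x)=-y$. Each is a generic point of $T$, and $\Gamma$ permutes them transitively.

Let $\widehat L$ be the field of Puiseux series in $\hbar$ over $L$. It contains $\K(\lambda)$, and the shifts extend to it as $\exp(\hbar\,\partial/\partial y_i)$. Its constants are the Puiseux series over $\C$. The coefficientwise action of $\Gamma$ commutes with the shifts and fixes $\K(\lambda)$.

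\begin{lem}\label{lem:split}
There is a decomposition $V\otimes\widehat L=\bigoplus_jV_j$ into pairwise non-isomorphic modules of rank one, such that $x^m$ acts on a generator of $V_j$ by $\xi_j^m(1+O(\hbar))$. The group $\Gamma$ permutes the $V_j$ as it permutes the $\xi_j$.
\end{lem}

\begin{proof}
The module $V$ is obtained by extension of scalars from $\C[T][\hbar]$, on which $y_i$ acts by $-(\hbar x_i\partial_i+x_i\partial_if)$. By \ref{K1}, this is free of rank $N$ over $\C[y,\hbar]$. Modulo $\hbar$ and over $L$, the operator $x^m$ is diagonal, with entries $\xi_j^m$.

Choose $m$ for which these entries are distinct. A change of basis $1+\hbar^nP$ alters the matrix of $x^m$ by $\hbar^n$ times the commutator of $P$ with its reduction, up to higher terms. So we can diagonalize $x^m$ by successive approximation.

A change of generator multiplies the scalar by which a shift acts on a line by $1+O(\hbar)$. The lines are therefore non-isomorphic, even for the single operator $x^m$. Hence they are canonical, they are stable under the other shifts, and $\Gamma$ permutes them.
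\end{proof}

We now view $G$ over the constants of $\widehat L$, in a basis adapted to the $V_j$. The Galois group $D$ of $V\otimes\widehat L$ is a diagonal subgroup of $G$. Taking leading coefficients defines a homomorphism $X^*(D)\to T(L)$ that sends the $j$th coordinate character to $\xi_j$.

Put $\overline T=T(L)/T(\C)$, a $\Q$-vector space, written additively. The $\xi_j$ are distinct in $\overline T$. Indeed, $\xi_j=c\,\xi_i$ with $c\in T(\C)$ gives $\theta f(cx)=\theta f(x)$ identically, so $c=1$ by primitivity. Also $\sum\xi_j=0$ in $\overline T$, because the coordinates of $\prod\xi_j$ are units of $\C[y]$.

The subgroup of $\overline T$ generated by the $\xi_j$ is the character group of a subtorus of $D$. Let $H$ be a maximal torus of $G$ containing that subtorus. Then $H$ is diagonal, its weights $\mu_1,\dots,\mu_N$ on $V$ are distinct, and there is a homomorphism
\begin{equation}\label{eq:spectrum}
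X^*(H)\longrightarrow\overline T,\qquad\mu_j\longmapsto\xi_j .
\end{equation}

\begin{lem}\label{lem:simple}
The group $G'$ is almost simple and acts irreducibly on $V$. Moreover $D\subseteq\Gm H$ and $G\subseteq\Gm G'$.
\end{lem}

\begin{proof}
A submodule of $V$ gives a $\Gamma$-stable sum of lines $V_j$, so $G$ acts irreducibly. By Lemma~\ref{lem:G}(3), a nontrivial character of $G/G^\circ$ has leading coefficient $\zeta\ne1$, so it is nontrivial on $D$. Thus $G=G^\circ D$. A $G^\circ$-submodule is a sum of coordinate lines, so it is stable under $D$. Hence $G^\circ$ and $G'$ act irreducibly.

The group $D$ centralizes $H$, so it acts on $G'$ through conjugation by elements of $H$. Schur's lemma gives the two inclusions.

It follows that every ideal $\mathfrak h$ of $\fg=\operatorname{Lie}G'$ is a $G$-submodule of $\End V$. It therefore corresponds to a difference module over $\K(\lambda)$. Join two indices $j\ne j'$ if some element of $\mathfrak h$ has a nonzero $(j,j')$ entry. This \emph{graph of $\mathfrak h$} is $\Gamma$-invariant.

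Suppose that $\fg=\mathfrak h_1\oplus\mathfrak h_2$ with both ideals nonzero. Then $V$ is a tensor product, and we may index its weights by pairs $(i,j)$. Each index takes at least two values. The rows and the columns are the connected components of the two graphs, so $\Gamma$ permutes the rows and permutes the columns. By \eqref{eq:spectrum},
\[
\xi_{ij}=\alpha_i+\beta_j\ \text{ in }\overline T,\qquad\sum\alpha_i=\sum\beta_j=0 .
\]

The product $\prod_j\xi_{1j}$ is fixed by the stabilizer of $\xi_{11}$, so it is a rational function of $\xi_{11}$. Its coordinates and their inverses are integral over $\C[y]$. They are therefore units of $\C[T]$, that is, constant multiples of monomials. Hence $\alpha_1=P\xi_{11}$ for a matrix $P\in M_d(\Q)$.

By transitivity, $\alpha_i=P\xi_{ij}$ for all $i,j$. Summing over $i$ gives $P\beta_j=0$, so $P^2\xi_{11}=P\xi_{11}$. Since $\xi_{11}$ is a generic point, $P^2=P$. The $\alpha_i$ are distinct, and so are the $\beta_j$, so $P\ne0,1$.

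At each solution we have $\sum_ry_r\dlog x_r=-df$, and hence $\sum_rdy_r\wedge\dlog x_r=0$. Averaging this identity over the first row gives $\sum_rdy_r\wedge\dlog(Px)_r=0$ at $x=\xi_{11}$. Substituting $y=-\theta f(x)$, we obtain
\[
\sum_{m\in\mathcal A}c_mx^m\,\langle m,\dlog x\rangle\wedge\langle{}^tPm,\dlog x\rangle=0 .
\]
So every $m\in\mathcal A$ lies in the kernel or in the image of ${}^tP$. This contradicts indecomposability.
\end{proof}

\begin{lem}\label{lem:odd}
If $G'$ is $\Sp_N$ or $\SO_N$, then $f$ is odd.
\end{lem}

\begin{proof}
There is an involution $j\mapsto j'$ for which $\mu_j+\mu_{j'}$ is independent of $j$. Since $\sum\xi_j=0$, it follows that $\xi_j+\xi_{j'}=0$ in $\overline T$. Thus $\xi_{1'}=c/\xi_1$ for some $c\in T(\C)$. Then $(\theta f)(c/x)=(\theta f)(x)$ identically, so $f(x)+f(c/x)$ is constant.
\end{proof}

\subsection{The polar polytope}

Extend the degree function of $\C(y)$ to $L$; it is the negative of a valuation. Composing it with \eqref{eq:spectrum} gives a homomorphism $w\colon X^*(H)\to\Q^d$ with $w(\mu_j)=\deg\xi_j$. An \emph{$\alpha$-string}, for a root $\alpha$, is a pair of weights $\nu,\nu+\alpha$ of $V$. We call $\alpha$ an \emph{edge root} if $w$ maps every $\alpha$-string onto the two ends of an edge of $\Delta^\circ$.

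\begin{lem}\label{lem:polytope}
\begin{enumerate}
\item Every $w(\mu_j)$ is a vertex of $\Delta^\circ$, and $n_F$ occurs exactly $v_F$ times.
\item The representation $V$ of $G'$ is minuscule.
\item Every edge of $\Delta^\circ$ is the image of an $\alpha$-string for some edge root $\alpha$.
\item If no other root has the same image under $w$ as the root $\alpha$, then $w(\alpha)\in\Z^d$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose a linear form $\tau$ in $y$ and a compatible system of roots of $\tau$. Let $z$ be the residue of $y/\tau$, a generic point of the hyperplane $\{\tau=1\}$. Under the substitution $x=\tau^{n_F}u$, the equation $\theta f(x)=-y$ reduces to
\begin{equation}\label{eq:leading}
\theta f_F(u)=-z .
\end{equation}
By \ref{K2} and homogeneity, this has $v_F$ solutions, all simple. Hensel's lemma lifts them to solutions of degree $n_F$. Since $\sum v_F=N$, there are no others.

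(2) The roots of any one length span the root space, and $w$ is nonzero on that space. So there is a root $\alpha$ of each length with $w(\alpha)\ne0$. Three distinct vertices are never collinear. Hence $|\langle\mu,\alpha^\vee\rangle|\le1$ for all weights $\mu$. By symmetry under the Weyl group, the same holds for all roots.

(3) Let $[n_F,n_{F'}]$ be an edge, and let $\Pi$ be the hyperplane spanned by $R=F\cap F'$. Take $\tau$ nonzero on $\Pi$. The leading coefficients $u_j$ of the $\xi_j$ solve the equations \eqref{eq:leading}. Extend the valuation of $\C(z)$ along $\Pi$ to an algebraic closure, and let $\deg'$ be its negative. Taking leading coefficients is multiplicative. So there is a homomorphism $w'\colon X^*(H)\to\Q^d$ with $w'(\mu_j)=\deg'u_j$. We establish two properties.

\emph{(a) Suppose $w(\mu)=n_E$ and $w'(\mu)\ne0$. Then $w'(\mu)$ is a positive multiple of $n_{E'}-n_E$, where $E'$ is a facet such that $E\cap E'$ spans $\Pi$.}

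Let $R'$ be the face of $E$ on which $w'(\mu)$ is maximal. By nondegeneracy, the leading terms of $\theta f_E(u)$ do not cancel. So the maximum is $\deg'z=0$, and the residue of $z$ lies in the span of $R'$. That residue is a generic point of $\Pi\cap\{\tau=1\}$, so the span of $R'$ contains $\Pi$. Since $w'(\mu)$ vanishes on $R'$, the span equals $\Pi$. Thus $R'=E\cap E'$ for a facet $E'$. The form $w'(\mu)$ is zero on $R'$ and nonpositive on $E$, which proves (a).

\emph{(b) Some weight $\mu$ over $n_F$ has $w'(\mu)\ne0$.}

The map $\theta f_F$ extends over the toric boundary divisor along which the monomials of $F\setminus R$ vanish and those of $R$ do not. On that divisor it equals $\theta f_R$, which dominates $\Pi$ by \ref{K2}. The order along the divisor is therefore a valuation of $\C(T)$ that lies over $\Pi$, and for which some coordinate is not a unit. Since $\tau$ is a unit along $\Pi$, this proves (b).

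Take $\mu$ as in (b). The weights over the edge are the vertices of a face of the weight polytope, and the edges of a minuscule weight polytope are roots. On that face, $\mu$ does not maximize the linear form that points towards $n_{F'}$. So there is a root $\alpha$ with $w(\mu+\alpha)=n_{F'}$.

By (a), $w'(\mu)$ is a positive multiple of $w(\alpha)$, and $w'(\mu+\alpha)$ is a nonpositive multiple. Hence $w'(\alpha)\ne0$. In any $\alpha$-string, one of the two weights therefore has $w'\ne0$. By (a), there is an edge parallel to $w(\alpha)$ at its image. The image of the other weight is a vertex on the same line, so it is the other end of that edge.

(4) Choose $j,j'$ with $\mu_j-\mu_{j'}=\alpha$. Since $D\subseteq\Gm H$, the point $\xi_j/\xi_{j'}\in T(L)$ depends only on $\alpha$. Two indices are joined in the graph of $\fg$ exactly when their weights differ by a root. The decomposition group of $\deg$ preserves this graph and the degrees. By the hypothesis on $\alpha$, it therefore fixes $\xi_j/\xi_{j'}$. Its fixed field has value group $\Z$.
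\end{proof}

\subsection{The classification}

We will use three observations.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} The weights over a vertex of $\Delta^\circ$ form a face of the weight polytope, so they are connected by roots killed by $w$. Reflections in these roots preserve the set of edge roots. If there is only one weight over $n_F$, then $v_F=1$ and $F$ is a simplex. In that case exactly $d$ edges meet at $n_F$, and their directions form a basis.

\item\label{P2} Let $u_1,\dots,u_h$ be nonzero vectors, all of whose subset sums are vertices of the convex hull of these sums. Then the $u_i$ are linearly independent. Indeed, suppose $\sum c_iu_i=0$ with some $c_i\ne0$, and put $I=\{i:c_i>0\}$. A linear form that exposes $\sum_{i\in I}u_i$ is positive on the $u_i$ with $i\in I$ and negative on the others. It is then positive on $\sum c_iu_i$, which is absurd.

\item\label{P3} If $\Delta^\circ=\{\sum t_iu_i:-t_i^-\le t_i\le t_i^+\}$ for a basis $(u_i)$, the volumes $v_F$ are the $2^d$ numbers $|\det(u_i)|^{-1}\prod_i(t_i^\pm)^{-1}$.
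\end{enumerate}

\begin{prop}\label{prop:class}
The group $G'$ is $\SL_N$, $\Sp_N$, $\SO_N$, or one of the groups in Theorem~\ref{thm:main}\textup{(2)}.
\end{prop}

\begin{proof}
By the list of minuscule representations, it suffices to treat the following: $\Lambda^r\C^n$ with $2\le r\le n-2$, the spin representation of $B_n$ with $n\ge3$, and the half-spin representations of $D_n$ with $n\ge5$. We use the standard coordinates $e_i$ and put $u_i=w(e_i)$. The images of the weights are written up to a common translation.

\emph{Exterior powers.} Suppose that two different values are repeated among the $u_i$, say $u_1=u_2\ne u_3=u_4$. Complete the subsets $\{1,2\}$, $\{1,3\}$ and $\{3,4\}$ by the same $r-2$ further indices. This gives three collinear vertices, which is impossible.

So there is a class of $m\ge1$ indices with a common value, which we normalize to $0$, and the remaining values $u_1,\dots,u_h$ are distinct and nonzero. Here $h=n-m$. By \ref{P1}, the vertices are the distinct points
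\[
u_I=\sum_{i\in I}u_i,\qquad I\subseteq\{1,\dots,h\},\quad r_0\le|I|\le r_1,
\]
where $r_0=\max(0,r-m)$ and $r_1=\min(r,h)$. The vertex $u_I$ has multiplicity $\binom m{r-|I|}$.

Form a graph on the nodes $0,1,\dots,h$, where $0$ stands for the class. Join two nodes when the roots between them are edge roots. By Lemma~\ref{lem:polytope}(3) this graph is connected, because the edge graph of $\Delta^\circ$ is. We claim that it is a star centred at $0$, after choosing the class suitably when $m=1$.

Suppose $m\ge2$, and let $i\ne j$ be nonzero nodes. There is a set $I$ with $i\in I$, $j\notin I$ and $r-m<|I|<r$. The points $u_I$, $u_I-u_i$, $u_I+u_j$ and $u_I-u_i+u_j$ are all vertices. The segment from the first to the last is a diagonal of this parallelogram, so it is not an edge. Thus $i$ and $j$ are not joined, and the graph is a star.

Suppose $m=1$. By \ref{P1}, exactly $d$ edges of the graph leave each set of $r$ nodes, and their directions are independent. Let $(A_{ij})$ be the adjacency matrix. For distinct nodes $i,j,i',j'$, complete the pairs $\{i,j\}$, $\{i',j'\}$, $\{i,i'\}$ and $\{j,j'\}$ by the same $r-2$ further nodes. Comparing the four counts gives
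\[
A_{ij}+A_{i'j'}=A_{ii'}+A_{jj'} .
\]
Two disjoint edges would therefore span a complete graph on four nodes. A set of nodes containing exactly two of these four would have four outgoing edges with dependent directions. So there are no disjoint edges, and a connected graph on $n\ge4$ nodes with this property is a star. This proves the claim.

Now suppose $r_1<h$, so that $r_1=r$. Each $u_I$ with $|I|=r$ has multiplicity one, and its edge directions are the $-u_i$ with $i\in I$. Hence $r=d$, and any $d$ of the $u_i$ form a basis. The tangent cone at $u_I$ contains $u_j-u_i$ for all $i\in I$ and $j\notin I$. Since $r\ge2$, it contains $u_j$. So any $d+1$ of the $u_i$ satisfy a unique relation, and its coefficients are positive.

If $h\ge d+2$, take two such relations among $d+2$ of the vectors and eliminate a common index. This gives a relation among $d+1$ vectors with mixed signs. Therefore $h=d+1$. The positive relation shows that $u_\varnothing$ is not a vertex, so $r_0>0$.

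By the duality $r\leftrightarrow n-r$, the inequality $r_0>0$ implies in the same way that $h-r_0=d$ and $r_1<h$. So if either inequality holds, then $r=d$, $h=d+1$, $r-m=1$ and $n=2d$.

The remaining case is $r_0=0$ and $r_1=h$. By \ref{P2}, $\Delta^\circ$ is a parallelepiped and $h=d\ge2$. Then \ref{P3} gives $\binom mr\binom m{r-2}=\binom m{r-1}^2$. This contradicts the strict log-concavity of binomial coefficients.

\emph{Type $B_n$, or type $D_n$ with some $u_i=0$.} Let $J$ be the set of $i$ with $u_i\ne0$. The images of the weights are the points $\frac12\sum_{i\in J}\pm u_i$. All choices of signs occur, equally often. By \ref{P2}, the $u_i$ with $i\in J$ form a basis. By \ref{P3}, $\Delta^\circ$ is centred at $0$, and $v_F=2^d/|\det(u_i)|$.

For $i\ne j$ in $J$, Lemma~\ref{lem:polytope}(4) applies to $e_i\pm e_j$. Hence $u_i\pm u_j\in\Z^d$. These vectors span a lattice of covolume $2|\det(u_i)|$, which is therefore at least $1$. Thus $N=2^dv_F\le2\cdot4^d$.

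\emph{Type $D_n$ with all $u_i\ne0$.} The weights are the sign vectors of a fixed parity. We may change the signs of the $e_i$, which at most changes that parity.

Suppose that two disjoint pairs of indices satisfy $u_i=\pm u_j$. We may assume $u_1=u_2$, $u_3=u_4$ and $u_1\ne-u_3$. Complete the patterns $(++++)$, $(+-+-)$ and $(----)$ by the same further signs, which is possible since $n\ge5$. This gives three collinear vertices.

So, after sign changes, there is one class of $m\le3$ indices with equal $u_i$, and there are no other coincidences up to sign. By \ref{P1}, a weight whose signs are constant on the class is alone over its vertex.

Form the graph of edge roots on the $n-m+1$ nodes, counting the class as one node. It is connected. Otherwise the product of the signs over one component would be constant along the edges of $\Delta^\circ$, and hence on all weights.

Choose a spanning tree, and an edge root for each of its $n-m$ edges. Such a root or its negative can be added to a weight exactly when the product of the two corresponding signs has a prescribed value. Choose signs, constant on the class, that meet all these prescriptions. If the parity is wrong, change the sign at a leaf other than the class.

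We obtain a vertex of multiplicity one with at least $n-m-1$ edges. By \ref{P1}, $n\le d+4$. Thus $N=2^{n-1}\le2^{d+3}\le2\cdot4^d$.
\end{proof}

\section{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:laws}}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
There are finitely many possible supports $\mathcal A\subseteq\Delta\cap\Z^d$. Primitivity and indecomposability depend only on $\mathcal A$. For each $\mathcal A$, nondegeneracy and oddness are constructible conditions on the coefficients, over $\Z[1/\ell]$.

Let $B$ be an integral locally closed subscheme of the nondegenerate locus. If $B$ does not dominate $\operatorname{Spec}\Z$, it lives in one characteristic, which we exclude by increasing $p_0$. By noetherian induction, it therefore suffices to prove the theorem on a dense open subset of every $B$ that dominates $\operatorname{Spec}\Z$. We may assume that all or none of the polynomials in $B$ are odd.

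Apply Theorem~\ref{thm:comparison} to the shifted constant sheaf on the graph of the universal polynomial. For general $b$ it gives $G_f\subseteq G$ and $G'_f=G'$. Lemma~\ref{lem:simple} and Proposition~\ref{prop:class} give the inclusion $G_f\subseteq\Gm G'_f$ and the list of groups. By Lemma~\ref{lem:odd}, the groups $\Sp_N$ and $\SO_N$ occur only for odd $f$.

Conversely, let $f$ be odd. Extend $k$, translate the variable and subtract a constant, so that $f(1/x)=-f(x)$. This does not change $G'_f$. Now $M_f^\vee\simeq M_f$. Write $*_!$ for convolution with compact supports. The evaluation $M_f*_!M_f\to\delta_1$ is induced by the trace map on
\[
\cH^0(M_f*_!M_f)_1=H^{2d}_c(T_{\bar k},\Ql)(d).
\]
The exchange of the two factors acts on this line through $x\mapsto1/x$, which acts trivially, and through the Koszul sign $(-1)^d$. So $G_f$ preserves a nondegenerate bilinear form of sign $(-1)^d$. Since $N\ge3$, this excludes $\SL_N$, and it decides between $\Sp_N$ and $\SO_N$.

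Finally, $\binom{2d}d$, $2\cdot4^d$ and $56$ are all at most $4^{d+1}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:laws}]
The complexity of $M_f$ is bounded in terms of $\Delta$, and $S(f,\chi)=\Tr\Theta(\chi)$ for unramified $\chi$.

(1) Let $\rho$ be trivial on the scalars. Then $\rho^{G_f}=\rho^{\GL_N}$, and Frobenius acts trivially on this space. Apply \ref{T3} and the Weyl criterion.

(2) The form found above is defined over $k_j$, so the arithmetic group lies in $\Sp_N$ or $\mathrm O_N$. The representation is minuscule, so $N$ is even. The inclusion $G_f\subseteq\Gm G'_f$ then gives $G_f=\Sp_N$ or $\SO_N$. Apply Lemma~\ref{lem:coset}.

(3) Take for $B$ an open subset of $\operatorname{Spec}\Z[1/\ell]$. Then $G\supseteq\SL_N$ by Proposition~\ref{prop:class} and Lemma~\ref{lem:odd}. The determinant, viewed as a character of $D$, maps to the constant $\prod\xi_j\in T(\Q)$. Setting $y=0$ identifies this constant with the product of the critical points of $f$, counted with multiplicity. It has infinite order by hypothesis, so $G=\GL_N$. Apply Corollary~\ref{cor:horizontal}.
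\end{proof}

\begin{rem}\label{rem:sharp}
The threshold in Theorem~\ref{thm:main} cannot be lowered below $\binom{2d}d$ for $d\ge3$. Choose distinct $z_1,\dots,z_d\in k$ and put $g(X)=X+\sum_i(X-z_i)^{-1}$. The values $x_i=P(z_i)$ are coordinates on the monic polynomials $P$ of degree $d$. Let $f(x)$ be the sum of $g$ over the roots of $P$.

Since $\sum_{P(X)=0}(X-z_i)^{-1}=-P'(z_i)/P(z_i)$, this $f$ is a Laurent polynomial. Its nonconstant monomials are the $x_j/x_i$ with $0\le i\ne j\le d$, where $x_0=1$. Thus $\Delta$ is the root polytope of $A_d$, and $N=\binom{2d}d$. Each face polynomial is a bilinear form whose matrix is a rescaled Cauchy matrix, possibly with a node at infinity. Such a matrix has full rank, so $f$ is nondegenerate. It is also primitive and indecomposable.

Up to normalization, $S(f,\chi)$ is the $d$th coefficient of the $L$-function of $\psi(g(X))\prod_i\chi_i(z_i-X)$ on the affine line minus the $z_i$. That $L$-function has degree $2d$. The same holds over every extension of $k$, so $M_f$ is the $d$th exterior power of an object of tannakian dimension $2d$. Hence $G_f$ lies in the image of $\GL_{2d}$ in $\Lambda^d\C^{2d}$. For $d\ge3$ this excludes case (1) of the theorem.
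\end{rem}

\end{document}
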